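\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ov}{\overline}
\newcommand{\kk}{\langle k\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\nopagebreak\bigskip}
\newcommand{\num}[1]{\par\medskip\noindent{\bf #1.}\ }
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{The Second Abel-Jacobi Map over Small Fields}
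\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
We show that a nonzero global two-form forces the Albanese kernel to have
infinite rank over every algebraically closed field of characteristic zero
other than $\ov\Q$, and that this is detected by the second Abel-Jacobi map
of M.~Saito [17].

Let $k$ be a subfield of $\C$ of finite transcendence degree, and $\M$ a
theory of mixed sheaves over $k$ with rational coefficients, as in [17],
(1.1). One example is given by the mixed Hodge modules whose de Rham part is
defined over $k$. Another is given by the systems of realizations, which also
contain $l$-adic sheaves. If $X$ is a smooth proper complex variety of
dimension $n$, then $\CH_0(X)_\Q$ carries a filtration $L$ whose step $L^2$ is
the kernel of the Albanese map ([17], (3.6)). The second Abel-Jacobi map is
$$
\Gr^2_Lcl:L^2\CH_0(X)_\Q\longrightarrow
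\Ext^2\bigl(\Q_{\kk},H^{2n-2}(X,\Q_{\kk}(n))\bigr).
$$
Its target is the inductive limit of extension groups of mixed sheaves on the
spectra of the finitely generated smooth $k$-subalgebras of $\C$.
Theorem 0.2 of [17], which is an analogue of Mumford's theorem [15], says that
the image is infinite dimensional if $\Gamma(X,\Omega^2_X)\ne0$. The cycles used
there come from more and more independent generic points of $X$, so the
transcendence degree of their fields of definition is unbounded. We prove
that algebraic extensions are enough.

\begin{claim}{0.1.~Theorem}
Let $F$ be an algebraically closed field with $k\subset F\subset\C$, and $X$ a
smooth proper $F$-variety with $\Gamma(X,\Omega^2_X)\neq0$. Assume one of the
following conditions.

{\rm(a)} $\trdeg_kF\ge2$.

{\rm(b)} $\trdeg_kF\ge1$, the field $k$ is finitely generated, and $\M$
contains $l$-adic sheaves for some prime $l$.

\noindent
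Then the cycles in $L^2\CH_0(X_\C)_\Q$ which are defined over $F$ have
infinite dimensional image under $\Gr^2_Lcl$. See {\rm(4.3--4)}.
\end{claim}

There is no hypothesis on the variation of $X$. In particular $F$ may be the
algebraic closure of a smallest field of definition of $X$. Taking $k=\Q$, we
get

\begin{claim}{0.2.~Corollary}
Let $F$ be an algebraically closed field of characteristic zero which is not
algebraic over $\Q$, and $X$ a connected smooth proper $F$-variety with
$\Gamma(X,\Omega_X^2)\ne0$. Then the Albanese kernel in $\CH_0(X)$ has
infinite rank. See {\rm(4.5)}.
\end{claim}

For the one remaining field $\ov\Q$, the conjecture of Beilinson [2] and
Bloch [4] predicts that the Albanese kernel vanishes. For mixed Hodge
modules, $\Gr_L^2cl$ is known to vanish on the cycles defined over $\ov k$, by
[17], (1.5).

The first nontrivial cycles in the Albanese kernel over a field of
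transcendence degree one are due to Bloch, Nori and Schoen, see [9], [19].
Green, Griffiths and Paranjape ([9], Thm.~2) found such a cycle over
$\ov{\Q(t)}$ on every surface with $p_g>0$ which is defined over a number
field. For varieties defined over a number field, and realizations including
\'etale cohomology, Saito [18] showed that a nonzero second graded piece of
the Chow group has a nonzero element defined in transcendence degree one. See
also Kahn [11] for the relation with Griffiths groups. In these results the
variety is constant, and the cycle depends on an additional parameter. Some
nonconstant families have been studied directly ([17], (3.7)) or by
infinitesimal invariants [23]. The latter involve two-forms on the base, and
give nothing in transcendence degree one.

The difficulty in the nonconstant case is the following. Let $X$ be the
geometric generic fiber of a family of surfaces over a curve $B$ defined over
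a number field. A zero-cycle on $X$ spreads out to a one-cycle on a
threefold. To show that the zero-cycle is nontrivial, we must consider the
Abel-Jacobi class of this one-cycle modulo the classes of all curves contained
in fibers. New curves occur at the points of $B$ where the Picard number jumps.
We call them the {\it Noether-Lefschetz points}. There may be infinitely many
of them, whereas Hilbert's irreducibility theorem controls only finitely many
at a time. We treat all of them at once by proving

\begin{claim}{0.3.~Theorem}
Let $\YY\to B$ be a smooth projective family of surfaces over a curve defined
over a number field $E$, with a semistable compactification as in {\rm(1.1)}.
For every sufficiently large prime $p$, there are a finite extension $E'/E$
and a geometrically irreducible covering of $B_{E'}$ of degree $p$ whose fiber
over every closed Noether-Lefschetz point is reduced and irreducible.
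See {\rm(2.2--3)}.
\end{claim}

The reason is that, on an arithmetic model of $B$, the branches of the
closures of the Noether-Lefschetz points have bounded multiplicity. See (1.2).
For the square of the universal elliptic curve, this is visible in Gross' theory of
quasi-canonical liftings [10]. In general we describe these points as zeros
of solutions of the $p$-adic Gauss-Manin equation, following Berthelot and
Ogus [3] and Maulik and Poonen [14] (see [24] for the semistable case). We
then count the zeros using the Frobenius structure, in the spirit of Dwork's
growth estimates [6]. The covering in (0.3) is approximated by
multisections of the family. Among these we find one with nonzero Abel-Jacobi
class by the specialization method of Terasoma [22] and Serre [20], as in the
constant case. The irreducibility of the fibers then implies that curves in
fibers cannot cancel the part of this class which has trace zero.

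We do not know whether (0.1) holds for mixed Hodge modules alone when
$\trdeg_kF=1$. We also prove nothing about the maps $\Gr^r_Lcl$ for $r\ge3$.

In \S1 we bound the multiplicities of the Noether-Lefschetz points. The
multisections are constructed in \S2, and their extension classes are studied
in \S3. We prove (0.1) and (0.2) in \S4.

\sect{1.~Noether-Lefschetz Points}

\num{1.1}
By a {\it base field} we mean a subfield $E$ of $\C$ of finite transcendence
degree which is either a number field, or a finite extension of $\kappa(z)$,
where $\kappa$ is a subfield and $z$ is transcendental over $\kappa$. A place of
$E$ is a finite prime in the first case, and a discrete valuation trivial on
$\kappa$ in the second. For a place $\pp$, let $W$ be the completed strict
henselization of its valuation ring, $K_0$ the fraction field of $W$, and $v$
the valuation of $\ov K_0$ with $v(K_0^*)=\mathbb Z$. Every finite extension
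of $K_0$ is totally ramified. In the number field case we use only unramified
places, and $p$ denotes the residue characteristic. So $v(p)=1$.

Let $B$ be a smooth geometrically connected affine curve over $E$, with smooth
compactification $\ov B$. Let $f:\YY\to B$ be a smooth projective morphism
whose fibers are geometrically connected surfaces. We assume that it extends
to a projective morphism $\ov f:\ov\YY\to\ov B$ such that $\ov\YY$ is smooth
and the fibers are reduced divisors with normal crossings. A point
$b\in B(\ov E)$ is a Noether-Lefschetz point if the Picard number of the fiber
$Y_b$ exceeds that of the geometric generic fiber. This depends only on the
underlying closed point.

We spread out $\ov f$ to a semistable family over a smooth projective model of
$\ov B$, defined away from finitely many places. Fix one of the remaining
places and an $E$-embedding $\ov E\to\ov K_0$. A point $b\in B(\ov E)$
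specializes to a closed point of the model over $W$. The completed local ring at this point is
$$
R=W[[t]],\qquad\text{with maximal ideal }\mathfrak m.
$$
If the point lies on the closure of $\ov B\setminus B$, we take for $t$ an
equation of this closure. Put
$$
e(b)=[K_0(t(b)):K_0],\qquad s(b)=v(t(b))\in(0,\infty].
$$
Note that $K_0(b)=K_0(t(b))$.

\begin{claim}{1.2.~Theorem}
There is a constant $c\ge1$ such that, for almost all places and all
embeddings $\ov E\to\ov K_0$, every Noether-Lefschetz point $b$ satisfies one
of the following conditions.

{\rm(i)} $e(b)\le c$.

{\rm(ii)} $E$ is a number field, $s(b)<c/p$, and $e(b)s(b)\le c$.
\end{claim}

The proof is given in (1.6). It is essential that $c$ does not depend on the
place.

\num{1.3}{\it The Gauss-Manin connection.}
Let $\HH=R^2\ov f_*\Omega^\bullet_{\ov\YY/\ov B}(\log)$, and let $h$ be its
rank. By [21], $\HH$ is the canonical extension of $\HH|_B$: it is locally
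free, and the connection $\nabla$ has logarithmic poles with nilpotent residues.
Moreover $\HH/F^1=R^2\ov f_*\OO$ is locally free. The canonical extension is
functorial and commutes with duality, so the cup product on $\HH$ is perfect. These properties
hold for the integral model at almost all places.

Let $\HH'$ be the largest $\nabla$-stable subbundle of $F^1$. By Deligne's
semisimplicity theorem ([5], 4.2.6), there is a horizontal retraction onto
$\HH'$ over $\C$. The horizontal retractions form an affine space defined
over $E$. So we have a horizontal decomposition over $E$
$$
\HH=\HH'\oplus\HH''.
$$
If $b$ is a Noether-Lefschetz point, then $Y_b$ has a line bundle
$\mathcal L$ whose de Rham Chern class satisfies
\begin{equation}\tag{1.3.1}
c_1(\mathcal L)\notin\HH'_b.
\end{equation}
Indeed, the rational horizontal sections of $\HH'_\C$ form a local system of
Hodge classes. By the Lefschetz $(1,1)$ theorem at a very general point, its
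rank is at most the generic Picard number.

Let $R$ be as in (1.1), and let $\OO^{\rm an}\subset K_0[[t]]$ be the ring of
series converging on the open unit disc. For $s>0$ put
$$
v_s\Bigl(\sum a_jt^j\Bigr)=\min_j\,(v(a_j)+js).
$$
This is a valuation, and it is nondecreasing in $s$. We extend it to
$\HH\otimes\OO^{\rm an}$ and $(\HH/F^1)\otimes\OO^{\rm an}$ by taking the minimum over the
coordinates in an $R$-basis. Let $S$ be the space of horizontal elements of
$\HH\otimes\OO^{\rm an}$. Its dimension over $K_0$ is at most $h$. For
$\lambda\in S$, we denote by $\ov\lambda$ its class modulo $F^1$.

\begin{claim}{1.4.~Lemma}
If $b$ is a Noether-Lefschetz point, there is a nonzero
$\lambda\in S\cap(\HH''\otimes\OO^{\rm an})$ such that $\ov\lambda$ vanishes at
$t(b)$.
\end{claim}

\begin{proof}
Take $\mathcal L$ as in (1.3.1), and a finite extension $K_1/K_0$ over which
$b$ and $\mathcal L$ are defined. Let $O_1$ be its ring of integers, with
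uniformizer $\varpi_1$. Let $\mathfrak Y_b$ be the model of $Y_b$ obtained from
the family over $R$ by the map $R\to O_1$, $t\mapsto t(b)$.

We first show that a positive power of $\mathcal L$ extends to
$\mathfrak Y_b$. This scheme is normal, and \'etale locally it is given by
$x_1\cdots x_i=\varpi_1^n$ in $\AAA^3_{O_1}$, or is smooth. In the first case, the substitution
$x_j=z_j^n$ $(j\le i)$ defines a finite surjective morphism from the regular
scheme $z_1\cdots z_i=\varpi_1$. Pulling back a Weil divisor and taking the
norm, we see that a multiple of it is Cartier. So we may assume that
$\mathcal L$ is a line bundle on $\mathfrak Y_b$.

Choose a finite affine covering $\{U_i\}$ of the closed fiber which
trivializes $\mathcal L$. On the formal completion of $\mathfrak Y_b$, the
bundle is given by a cocycle $g'_{ij}$. Lift the reduction of $g'_{ij}$ to a
unit $g_{ij}$ on the $\mathfrak m$-adic completion of the family over $R$. Then
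$\delta g\equiv1\pmod{\mathfrak m}$, where $\delta$ is the \v Cech
differential.

Over a closed disc $v(t)\ge s$, with $s>0$ rational, the $U_i$ define an
affinoid covering of the rigid analytic family, and $\log\delta g$ converges
there. With a suitable sign, the pair
$$
(\log\delta g,\ \pm d\log g)
$$
is a $2$-cocycle in the \v Cech-de Rham complex of the total space over
$K_0$. Its class in relative logarithmic de Rham cohomology is therefore
horizontal. Letting $s$ tend to $0$, we get $\mu\in S$.

Over $b$ we have $g=g'g''$ with $g''\equiv1\pmod{\varpi_1}$. So the cocycle
differs there from $(0,\pm d\log g')$ by the coboundary of $\log g''$. Hence
$\mu(t(b))=\pm c_1(\mathcal L)$, which lies in $F^1$ but not in $\HH'_b$. The
component $\lambda$ of $\mu$ in $\HH''$ is then nonzero, and
$\ov\lambda=\ov\mu$ vanishes at $t(b)$.
\end{proof}

\begin{claim}{1.5.~Lemma}
Put $\theta=h/(p-1)$ if $E$ is a number field, and $\theta=0$ otherwise. There
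is a constant $c'$ such that the following hold for almost all places, all
$R$, all $s>0$ and all nonzero $\lambda\in S$.

{\rm(i)} If $\lambda\in\HH''\otimes\OO^{\rm an}$, then
$v_s(\lambda)\le v_s(\ov\lambda)\le v_s(\lambda)+c's$.

{\rm(ii)} If $s\ge\theta$, then $v_s(\lambda)=v(\lambda(0))$.

{\rm(iii)} If $E$ is a number field, then
$v_s(\lambda)-v_{s/p}(\lambda)\le2h+1$.
\end{claim}

\begin{proof}
(i) The first inequality is clear. Cover $\ov B$ by finitely many affine open
sets $U$ on which the dual of $\HH/F^1$ has a basis $\{\omega_\alpha\}$. Choose on
each $U$ a nonzero vector field $\partial$ vanishing on $U\setminus B$. At the
generic point, the linear forms $\nabla_\partial^i\omega_\alpha$ $(0\le i<h)$
span a $\nabla$-stable space, whose annihilator is $\HH'$. So there are a nonzero
function $\Delta$ and sections $\psi_{i,\alpha}$ of $\HH$ on $U$ such that
$$
\Delta\cdot\lambda=\sum_{i,\alpha}
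(\nabla^i_\partial\omega_\alpha)(\lambda)\,\psi_{i,\alpha}
$$
for every section $\lambda$ of $\HH''$. For horizontal $\lambda$, the
coefficients are equal to $\partial^i(\omega_\alpha(\lambda))$.

At almost all places, the models of the sets $U$ cover that of $\ov B$, all
these data are integral, and the reduction of $\Delta$ is nonzero with zeros
of order at most a constant $c''$. Thus $v_s(\Delta)\le c''s$. Furthermore
$\partial\in R\,d/dt$ lowers $v_s$ by at most $s$. This gives
$$
v_s(\lambda)+c''s\ge v_s(\ov\lambda)-(h-1)s.
$$

(ii) In an $R$-basis we have $\nabla_{t\,d/dt}=t\,d/dt+\sum A_jt^j$, where the
matrices $A_j$ are integral and $A_0$ is nilpotent. If
$\lambda=\sum\lambda_jt^j$, then
$$
(j+A_0)\lambda_j=-\sum_{i<j}A_{j-i}\lambda_i.
$$
For $j>0$ the matrix $j^h(j+A_0)^{-1}$ is integral. Hence
$v(\lambda_j)\ge v(\lambda_0)-h\,v(j!)\ge v(\lambda_0)-j\theta$.

(iii) Extend the Frobenius of $W$ to $R$ and $\OO^{\rm an}$ by $t\mapsto t^p$.
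The logarithmic de Rham cohomology of the family over $R$ is the logarithmic
crystalline cohomology of its reduction modulo $p$ ([12], \S6). It has therefore a
semilinear horizontal endomorphism $\varphi$, which respects the cup product
and multiplies the Chern class of a relatively ample line bundle by $p$. At almost
all places the square of this class generates the cohomology in degree four.
Since the cup product is perfect, the matrix $\Phi$ of $\varphi$ on
$\HH\otimes R$ and the matrix $p^2\Phi^{-1}$ both have entries in $R$. So
$\varphi$ acts bijectively on $S$, and
\begin{equation}\tag{1.5.1}
v_s(\lambda)\le v_{s/p}(\varphi\lambda)\le v_s(\lambda)+2.
\end{equation}

Consider the $W$-lattices $S_s=\{\lambda\in S:v_s(\lambda)\ge0\}$. We have
$$
\varphi S_s\subset S_{s/p}\subset S_s.
$$
The length of $S_s/\varphi S_s$ is the valuation of the determinant of
$\varphi$ on $S$, and does not depend on $s$. For large $s$ we have
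$S_s=S_{s/p}$ by (ii), and then $p^2S_s\subset\varphi S_s$ by (1.5.1). So the
length is at most $2h$, and $p^{2h}S_s\subset S_{s/p}$ for every $s$. After
multiplying $\lambda$ by a power of $p$, we may assume $0\le v_s(\lambda)<1$.
Then $v_{s/p}(\lambda)\ge-2h$.
\end{proof}

\num{1.6}{\it Proof of} (1.2).
Put $e=e(b)$ and $s=s(b)$. If $s=\infty$, then $e=1$. Otherwise take
$\lambda$ as in (1.4). The coordinates of $\ov\lambda$ have coefficients in
$K_0$, so they are divisible in $\OO^{\rm an}$ by the minimal polynomial $Q$ of $t(b)$. We
have $v_s(Q)=es$ and $v_{s/2}(Q)=es/2$. Using (1.5)(i), we get
$$
es/2\le v_s(\ov\lambda)-v_{s/2}(\ov\lambda)
\le v_s(\lambda)-v_{s/2}(\lambda)+c's.
$$
If $s\ge2\theta$, this gives $e\le2c'$ by (1.5)(ii). If $s<2\theta$, then $E$ is
a number field and $s<4h/p$, and we may assume $4h/p\le1$. Since
$v_{s/2}\ge v_{s/p}$, (1.5)(iii) gives $es\le4h+2+2c'$. So we can take
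$c=4h+2+2c'$.\qed

\sect{2.~Construction of Multisections}

\num{2.1}
We keep the notation of (1.1). Let $g:\CC\to B$ be a smooth projective family
of geometrically connected curves with a section $x$. Extend it to a morphism
$\ov g:\ov\CC\to\ov B$ from a smooth projective surface. The section extends,
and $\ov g$ is smooth along it. Let $N=\OO(x)|_x$, viewed as a line bundle on
$\ov B$. Writing $N$ as a difference of very ample line bundles, we find finite
morphisms $u_1,u_2:\ov B\to\PP^1$ with
$$
N\simeq u_1^*\OO(1)\otimes u_2^*\OO(-1).
$$
Enlarge the constant $c$ of (1.2) so that $\deg u_i\le c$, and fix an integer
$m>2c$.

Let $p>mc^2$ be a sufficiently large prime. Choose a place $\pp$ at which
(1.2) holds and the $u_i$ extend to finite morphisms of the models. If $E$ is
a number field, we take $\pp$ above $p$. Let $\pi\in\ov E$ be an $m$-th root
of a uniformizer of $E$ at $\pp$. Put $E'=E(\pi)$, and let $\pp'$ be its unique
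place above $\pp$. We define a rational function on $\ov B_{E'}$ by
$$
w=\frac{u_1+\pi}{1+\pi^2u_1}\quad\text{if $E$ is a number field,}\qquad
w=\pi\quad\text{otherwise.}
$$
Let $D$ be the reduced divisor formed by the zeros of $u_1+\pi$, $u_2+\pi$ and
$1+\pi^2u_1$. Put $B_1=\ov B_{E'}\setminus D$. Then $w$ is a unit on $B_1$, and
$N|_{B_1}$ has a generator $\nu$. The inequalities
$$
v(u_1+\pi)\le1/m,\qquad v(u_2+\pi)\le1/m,\qquad v(1+\pi^2u_1)\le0
$$
define an affinoid subdomain $\mathcal A$ of $B_1$ over the completion
$E'_{\pp'}$. Here a pole is considered to have valuation $-\infty$.

\begin{claim}{2.2.~Proposition}
For every embedding $\ov E\to\ov K_0$, every Noether-Lefschetz point $b$ lies
in $\mathcal A$, and $w(b)$ is not a $p$-th power in $K_0(\pi,b)$.
\end{claim}

\begin{proof}
Put $e=e(b)$ and $r=[K_0(\pi,b):K_0(b)]\le m$. The normalized valuation of
$K_0(\pi,b)$ is ${\rm ord}=er\,v$. In particular
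\begin{equation}\tag{2.2.1}
0<{\rm ord}(\pi)<{\rm ord}(\pi^2)\le2c<p\qquad\text{in case (1.2)(i).}
\end{equation}

Let $u$ be $u_1$ or $u_2$. If $u(b)$ is integral, choose $a\in W$ with the
same reduction, taking $a=0$ if this reduction is zero, and put
$\delta=u(b)-a$. Otherwise put $a=\infty$ and $\delta=1/u(b)$. Then
$\delta\in K_0(b)$ and $v(\delta)>0$. Hence
\begin{equation}\tag{2.2.2}
v(\delta)\ge1/c>2/m\qquad\text{in case (1.2)(i).}
\end{equation}
In case (1.2)(ii), the function $u-a$ (or $1/u$) is an element of $R$ congruent
modulo $p$ to a unit times $t^j$, with $1\le j\le c$. Since
$js(b)<c^2/p<1/m$, we get $v(\delta)=js(b)$. Hence
\begin{equation}\tag{2.2.3}
v(\delta)<1/m,\qquad 0<{\rm ord}(\delta)\le mc^2<p\qquad\text{in case (1.2)(ii).}
\end{equation}
In both cases $v(\delta)$ is different from $1/m$ and $2/m$. So
$v(\delta+\pi)\le1/m$ and $v(1+\pi^2/\delta)\le0$. This gives the inequalities
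defining $\mathcal A$ in the cases $a=0$ and $a=\infty$ respectively. In the
other cases they are clear.

If $E$ is not a number field, the second assertion follows from (2.2.1).
Assume $E$ is a number field, and take $u=u_1$. According as $a$ is finite or
not, put
$$
w'=w(b)-a=\frac{\delta+\pi(1-a\pi u(b))}{1+\pi^2u(b)}
\qquad\text{or}\qquad
w'=\frac1{w(b)}=\frac{\delta+\pi^2}{1+\pi\delta}.
$$
By (2.2.1--3) we have $v(w')<1$ and $0<{\rm ord}(w')<p$. This settles the case
$a=\infty$. If $a$ is finite, write $a\equiv a_1^p\pmod p$ with $a_1\in W$. An
equality $w(b)=y^p$ would give $w'\equiv(y-a_1)^p\pmod p$. Then
${\rm ord}(w')$ would be divisible by $p$, a contradiction.
\end{proof}

\num{2.3}{\it Proof of} (0.3).
Apply (2.1) to $\CC=B\times\PP^1$, and take the normalized covering $y^p=w$.
It is geometrically irreducible, because $w$ is nonconstant of degree less than
$p$. As $p$ is prime, (2.2) shows that $y^p-w(b)$ is irreducible over $E'(b)$
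for every Noether-Lefschetz point $b$.\qed

\begin{claim}{2.4.~Proposition}
Let $p$ be sufficiently large, and then let $j$ be sufficiently large. The
$E'$-vector space
$$
\Lambda=\Gamma\bigl(\ov\CC_{E'},\OO(px+j\,\ov g^*D)\bigr)
$$
defines an embedding of $\CC_{E'}$ into a projective space. It contains a
nonempty $\pp'$-adically open subset $\Omega$ with the following property. For
$\sigma\in\Omega$ and every closed Noether-Lefschetz point $b$ of $B_{E'}$, the
zero scheme of $\sigma$ on $g^{-1}(b)$ is the spectrum of a field of degree $p$
over $E'(b)$.
\end{claim}

\begin{proof}
The first assertion holds because $\OO(px)$ is relatively very ample over $B$
and $D$ is ample on $\ov B$.

The maps $R^1\ov g_*\OO((i-1)x)\to R^1\ov g_*\OO(ix)$ are surjective, and hence
bijective for large $i$. So $\ov g_*\OO(px)\to N^p$ is surjective for large
$p$. Then the restriction $\Lambda\to\Gamma(\ov B_{E'},N^p(jD))$ is surjective for
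large $j$. Let $\sigma_x$ and $\sigma_D$ be the canonical sections of $\OO(x)$ and
$\OO(D)$. For large $j$ the section $\sigma_D^jw\nu^p$ is regular, so we can choose
$\sigma_0\in\Lambda$ with
$$
\sigma_0|_x=-\sigma_D^j\,w\,\nu^p.
$$

We now deform to the normal bundle of $x$. For
$(\varepsilon,\sigma)\in\AAA^1\times\Lambda$, consider the pairs $(P,y)$, where
$P\in\ov g^{-1}(B_1)$ and $y$ is in the fiber of $\OO(x)$ at $P$, which satisfy
\begin{equation}\tag{2.4.1}
\sigma_x(P)=\varepsilon y,\qquad \sigma_D^j\,y^p+\sigma(P)=0.
\end{equation}
The second equation is monic in $y$ up to a unit. So these pairs form a scheme
which is proper over $B_1\times\AAA^1\times\Lambda$. For $\varepsilon\ne0$ we get
the zero scheme of $\sigma+\varepsilon^{-p}\sigma_D^j\sigma_x^p\in\Lambda$. For
$(\varepsilon,\sigma)=(0,\sigma_0)$ we get the covering $(y/\nu)^p=w$ of $B_1$.
Along this covering, the Jacobian matrix of (2.4.1) with respect to the relative
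coordinates $\sigma_x$ and $y$ is triangular and invertible. The scheme
(2.4.1) is therefore finite \'etale over a Zariski neighborhood of
$B_1\times\{(0,\sigma_0)\}$.

Let $A$ be the affinoid algebra of $\mathcal A$. Let $A_i$ be that of the
product of $\mathcal A$ with the polydisc of radius $|\pi|^i$ around
$(0,\sigma_0)$. Every element of the kernel of $\varinjlim A_i\to A$ has norm
tending to zero as $i$ increases. By Newton's method, $\varinjlim A_i$ is henselian
along this kernel. So (2.4.1) defines a finite \'etale algebra over
$\varinjlim A_i$, and this algebra is isomorphic to the base change of its
restriction to $A$. The isomorphism is defined over some $A_i$.

It follows that, for $(\varepsilon,\sigma)$ close to $(0,\sigma_0)$ and for all
points $b$ of $\mathcal A$ simultaneously, the fiber of (2.4.1) is isomorphic
over $E'_{\pp'}(b)$ to the scheme $y^p=w(b)$. If $b$ is a Noether-Lefschetz
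point, this is the spectrum of a field by (2.2). Now fix a small nonzero
$\varepsilon\in E'$, and let $\Omega$ be the translate by
$\varepsilon^{-p}\sigma_D^j\sigma_x^p$ of a small neighborhood of $\sigma_0$.
\end{proof}

\sect{3.~Extension Classes}

\num{3.1}
In case (a) of (0.1), let $E$ be a finite extension of $\ov k(z)$, with
$z\in\C$ transcendental over $k$. In case (b), let $E$ be a finite extension of
$k$. In both cases $E$ is a base field and is Hilbertian. We write $G_E$ for its
absolute Galois group.

For an $E$-variety $Z$, we denote by $\Ext^i_Z$ the extension groups in the
bounded derived category of $\M(Z/E,\Q)_{\kk}$, see [17], (2.1). These derived
categories are stable under the standard functors, compatibly with the
forgetful functor to mixed Hodge modules on $Z_\C$ ([17], (2.8)). The constant
object is denoted by $\Q$. An object is called smooth if its underlying complex is a
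local system in degree zero. If $V$ is smooth, an element of $\Ext^2_Z(\Q,V)$ has
a {\it topological class} in $H^2(Z_\C,V)$. This is a Hodge class, that is, a
morphism of mixed Hodge structures from $\Q$.

Each smooth object $V$ used below, on a connected smooth variety $Z$, gives a
continuous $l$-adic representation $V_l$ of the \'etale fundamental group
$\pi_1(Z)$. It extends the monodromy representation on $Z_\C$. The construction is
exact, and compatible with pull-back and with finite \'etale direct image. In
case (b), $V_l$ is part of the data, see [17], (2.5)(iii). In case (a), fix any prime
$l$. The object is represented on a model of $Z$ over $\ov k$, and $V_l$ is
obtained from the local system on this model, provided that the local system
has an invariant lattice. This condition is preserved by subquotients,
extensions and higher direct images, so it holds for all our objects.

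We use Hilbert's irreducibility theorem in the following form.

\smallskip\noindent
(3.1.1) {\it Let $T$ be a dense open subset of an affine space over $E$, and
let $\pi_1(T)\to GL_r(\Q_l)$ be a continuous representation. The points
$\sigma\in T(E)$ for which $G_E$ has the same image as $\pi_1(T)$ are dense for
the topology defined by any place of $E$.}

\smallskip\noindent
Indeed, the image has an open Frattini subgroup, so these points contain a
Hilbert set ([20], 10.6, and [22]). Hilbert sets are dense by [7], Lemma 3.4.

\num{3.2}
Let $f:\YY\to B$ be as in (1.1). Let $V$ be a smooth quotient of
$R^2f_*\Q(2)$ such that the divisor classes of the geometric generic fiber map
to zero in $V(-1)$. Polarizable Hodge structures are semisimple, so a Hodge class
in $V_b(-1)$ lifts to a divisor class on $Y_b$. Hence:

\smallskip\noindent
(3.2.1) {\it If $b\in B(\C)$ is not a Noether-Lefschetz point, then $V_b(-1)$
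has no nonzero Hodge class. In particular, $H^0(Z,V(-1))$ has none if $Z$ is a
connected smooth complex variety dominating $B_\C$.}

\begin{claim}{3.3.~Lemma}
Let $g:\CC\to B_\C$ be a smooth projective family of connected curves, and
$\xi\in H^2(\CC,V)$ a nonzero Hodge class. Then $\xi$ remains nonzero after
base change by a dominant morphism $B'\to B_\C$ of smooth affine curves. It
also remains nonzero on every dense Zariski-open subset of $\CC$.
\end{claim}

\begin{proof}
Since $B$ is an affine curve, we have an exact sequence
$$
0\to H^1(B_\C,R^1g_*\Q\otimes V)\to H^2(\CC,V)\to H^0(B_\C,V(-1)),
$$
and similarly over $B'$. By (3.2.1), $\xi$ belongs to the first group. The image
of $\pi_1(B')$ has finite index in $\pi_1(B_\C)$, so the pull-back is injective on
this group.

For the second assertion we may therefore shrink $B_\C$, and assume that the
complement $Z$ of the open subset is finite \'etale over the base. If $\xi$
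vanishes outside $Z$, it comes from the pure polarizable Hodge structure
$H^0(Z,V(-1))$. It then comes from a Hodge class, and is zero by (3.2.1).
\end{proof}

\begin{claim}{3.4.~Proposition}
Let $g:\CC\to B$ be as in {\rm(2.1)}, and let $\xi\in\Ext^2_\CC(\Q,V)$ have
nonzero topological class. After a finite extension of $E$, there is a smooth
geometrically connected curve $Z\subset\CC$, with $q:Z\to B$ finite of some degree
$p$, such that
$$
\xi|_Z-\frac1p\,q^*q_*(\xi|_Z)\in\Ext^2_Z(\Q,V)
$$
is nonzero on every dense open subset of $Z_{E''}$, for every finite extension
$E''/E$. Here $q_*$ denotes the trace.
\end{claim}

\begin{proof}
Apply (2.4) with a prime $p>l^{\,{\rm rank}\,V}$, and replace $E$ by $E'$. By
Bertini's theorem, there is a dense open subset $T$ of the affine space $\Lambda$
over which the zero scheme $Z_\sigma\subset\CC$ is smooth, geometrically
connected, and contains no fiber of $g$. Let $\ZZ\subset\CC\times T$ be the
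universal zero scheme. Then $q:\ZZ\to B\times T$ is finite flat of degree $p$,
and $\rho:\ZZ\to T$ is a smooth family of affine curves. Shrinking $T$, we may
assume that the $R^i\rho_*V$ are smooth and commute with base change. They vanish
for $i\ge2$, so we have a morphism $\rho_*V\to R^1\rho_*V[-1]$. The class
$$
\xi'=\xi|_\ZZ-\frac1p\,q^*q_*(\xi|_\ZZ)\in\Ext^2_\ZZ(\Q,V)
$$
thus defines an extension of smooth objects on $T$
\begin{equation}\tag{3.4.1}
0\to R^1\rho_*V\to\mathcal E\to\Q\to0.
\end{equation}

\smallskip
{\it Step} 1. {\it The extension of local systems on $T_\C$ underlying {\rm(3.4.1)}
does not split.}
We work over $\C$ with topological classes. Let $T_1$ be the intersection of $T$
with a general affine line $\{\sigma_1+\tau\sigma_2\}$. Since $T_1$ is an affine
curve,
$$
H^2(\rho^{-1}(T_1),V)=H^1(T_1,R^1\rho_*V).
$$
So a splitting would imply that $\xi'$ vanishes on $\rho^{-1}(T_1)$.

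Over a dense open subset $B'$ of $B$, the sections $\sigma_1$ and $\sigma_2$ have no
common zero. They define a finite morphism
$$
\ov q=(g,-\sigma_1/\sigma_2):g^{-1}(B')\to B'\times\PP^1.
$$
Over $B'$, the variety $\rho^{-1}(T_1)$ is identified with the open subset
$\ov q^{-1}(B'\times T_1)$ of $\CC$, and $q$ with the restriction of $\ov q$. The
trace $\ov q_*\xi$ is a Hodge class in
$H^2(B'\times\PP^1,V)=H^0(B',V(-1))$, so it is zero by (3.2.1). Thus $\xi'=\xi$ on
this open subset, and this class is nonzero by (3.3).

\smallskip
{\it Step} 2. {\it Choice of $Z$.}
By (3.1.1), there is $\sigma\in\Omega\cap T(E)$ such that $G_E$ and $\pi_1(T)$ have
the same image in $GL(\mathcal E_l)$. Put $Z=Z_\sigma$. By Step 1, the fiber of
(3.4.1) at $\sigma$ has a nonzero class
$$
\gamma\in H^1(G_E,H^1(Z,V)_l).
$$
This is the image of $\xi'|_Z$ under the map defined by truncation as above. The
map is compatible with traces, with restriction to open subsets of $Z$, and with
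finite extensions of $E$. We indicate by a superscript $0$ the kernel of the trace
$q_*$, which is a direct summand. Since $q_*\xi'=0$, the class $\gamma$ belongs to
$H^1(G_E,H^1(Z,V)^0_l)$.

\smallskip
{\it Step} 3. {\it Removing Noether-Lefschetz fibers.}
Let $\Sigma$ be a finite set of closed Noether-Lefschetz points of $B$, and put
$Z_\Sigma=Z\setminus q^{-1}(\Sigma)$. We have an exact sequence of $G_E$-modules
\begin{equation}\tag{3.4.2}
0\to H^1(Z,V)^0_l\to H^1(Z_\Sigma,V)^0_l\to
\bigoplus_{b\in\Sigma}H^0(q^{-1}(b),V(-1))^0_l.
\end{equation}
We claim that the last term has no nonzero invariants. Since $\sigma\in\Omega$, the
fiber $q^{-1}(b)$ is a single point $b'$, and $G_{E(b')}$ has index $p$ in
$G_{E(b)}$. So the index between their images in $GL(V(-1)_l)$ divides $p$. On the
other hand, a compact subgroup of $GL_r(\Q_l)$ preserves a lattice, and so it has no
open subgroup of prime index $p>l^r$. The two images are therefore equal. The
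invariants in $H^0(b',V(-1))_l$ then all come from $b$, and the trace multiplies
them by $p$. This proves the claim.

By (3.4.2), $\gamma$ has nonzero image in $H^1(G_E,H^1(Z_\Sigma,V)_l)$. By
corestriction, the image stays nonzero on every open subgroup of $G_E$. Hence
$\xi'$ is nonzero on $(Z_\Sigma)_{E''}$ for all $\Sigma$ and all finite extensions
$E''/E$.

\smallskip
{\it Step} 4. {\it Removing the other points.}
Let $U$ be a dense open subset of $Z_{E''}$. Let $U'$ be the union of $U$ and of
the points which do not lie over Noether-Lefschetz points. Then $U'$ contains
some $(Z_\Sigma)_{E''}$, so $\xi'|_{U'}\ne0$. In the localization sequence
$$
\bigoplus_{b'\in U'\setminus U}\Hom(\Q,V_{b'}(-1))\to
\Ext^2_{U'}(\Q,V)\to\Ext^2_U(\Q,V),
$$
the first term vanishes by (3.2.1). So $\xi'|_U\ne0$.
\end{proof}

\sect{4.~Proof of the Main Theorems}

\num{4.1}{\it The universal class.}
Let $X$ be as in (0.1). We may assume that it is connected, of dimension $n$.
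Put $d=2$ in case (a) and $d=1$ in case (b). For varieties over $\ov k$, mixed
sheaves and their extension groups are understood in the limit over the finite
extensions of $k$.

Take a smooth projective variety mapping birationally onto $X$, and in it a
smooth surface $Y$ which is a complete intersection of ample divisors. The
resulting morphism $i:Y\to X$ induces a surjection on $H_2$, by the weak Lefschetz
theorem. By Murre [16], there is an idempotent
$\Pi\in\CH^2(Y\times Y)_\Q$ which acts on $H^j(Y)$ as the identity for $j\le2$ and
as zero for $j>2$.

We spread out these data over a smooth $\ov k$-variety $S$ with
$\ov k(S)\subset F$ and $\dim S\ge d$. Let $f:\YY\to S$ be the model of $Y$. Let
$H$ be the smooth object on $S$ which represents $H^{2n-2}(X,\Q_{\kk}(n))$. It is a
quotient of $R^2f_*\Q(2)$. Its Hodge component of type $(-2,0)$ is nonzero at
every point.

The correspondence $\Pi$ acts on $f_*\Q$ by an idempotent ([17], (3.5)), after
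shrinking $S$. On $\tau_{\ge3}f_*\Q$ this action is also nilpotent, and hence zero.
So it factors through $\tau_{\le2}f_*\Q$, and gives a morphism
$$
f_*\Q(2)\to R^2f_*\Q(2)[-2]\to H[-2].
$$
Applying this to the class of the diagonal in $\Ext^4_\YY(\Q,f^*f_*\Q(2))$, we get
$$
\xi\in\Ext^2_\YY(\Q,H).
$$
This is the class used in [17], (4.4). It has the following two properties.

\smallskip\noindent
(4.1.1) For $s\in S(\C)$, the topological class of $\xi$ in $H^2(Y_s,\Q)\otimes H_s$
corresponds by Poincar\'e duality to the surjection $H^2(Y_s,\Q(2))\to H_s$.

\smallskip\noindent
(4.1.2) For $P\in Y(F)$, the cycle $i_*\Pi_*P$ belongs to $L^2$, and its image by
$\Gr_L^2cl$ is $P^*\xi$.

\smallskip\noindent
The first holds because $\Pi$ is the identity on $H^2$. The second is the
compatibility of the cycle map with correspondences ([17], (3.5.2)). So we have to
show that the classes $P^*\xi$, for $P\in Y(F)$, span an infinite dimensional space.

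\begin{claim}{4.2.~Lemma}
Let $V$ be a smooth object on a smooth $\ov k$-variety $U$, and
$\alpha\in\Ext^2_U(\Q,V)$. Say that $\alpha$ vanishes at a scheme point $u$ if it is
zero on a dense smooth open subset of the closure of $u$.

{\rm(i)} If a morphism of smooth varieties $U'\to U$ maps $u'$ to $u$, then $\alpha$
vanishes at $u$ if and only if its pull-back vanishes at $u'$.

{\rm(ii)} If $\alpha$ vanishes at $u$, then it vanishes at every specialization of
$u$.
\end{claim}

\begin{proof}
(i) One implication is clear. For the other, restrict to a subvariety on which the
pull-back is zero and which is finite \'etale over an open subset of the closure
of $u$. Then take the trace. Compare [17], (2.6).

(ii) We blow up the closure of $u$ along the closure of the specialization, and
resolve singularities. By (i) we may then assume that $u$ is the generic point of
$U$, and that the specialization is the generic point of a divisor $\iota:D\to U$.
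Shrinking $U$ around this point, we may assume that $D$ is smooth and principal, and
that $\alpha$ is zero on $U\setminus D$. Then $\alpha=\iota_*\beta$ with
$\beta\in\Hom_D(\Q,V(-1))$, and $\iota^*\alpha$ is the product of $\beta$ with
$\iota^*cl(D)$. But $cl(D)=0$, because $D$ is principal.
\end{proof}

By (i), if $P$ is a complex point of $U$, then $P^*\alpha$ is zero in the limit over
the subalgebras of $\C$ if and only if $\alpha$ vanishes at the scheme point under
$P$.

\num{4.3}{\it Proof of} (0.1) {\it when $\trdeg_kF=d$.}
We use only the quotient $H$ of $R^2f_*\Q(2)$, the nonvanishing of its component of
type $(-2,0)$, and (4.1.1).

Write $F$ as the algebraic closure of the function field $K$ of a smooth
geometrically connected affine curve $B$ over a field $E$ as in (3.1), such that
$f$, $H$ and $\xi$ are defined over $B$. We may replace $K$ by a finite extension
(and $E$ by its algebraic closure in $K$), and shrink $B$. So we may assume that the
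N\'eron-Severi group of $Y$ is generated by divisors defined over $K$. Let $V$ be the
quotient of $H$ by their classes. It is nonzero and satisfies (3.2). We write again
$\xi$ for the image of $\xi$ in $\Ext^2_\YY(\Q,V)$.

Suppose that the classes $P^*\xi$ span a finite dimensional space. Enlarging $K$,
we may assume that
\begin{equation}\tag{4.3.1}
\text{this space is spanned by the classes of sections }P_1,\dots,P_r\text{ of }f.
\end{equation}

We next construct a family of curves to which (3.4) applies. A general pencil of
hyperplane sections of $Y$ gives a smooth projective family of connected curves
$g:\CC_U\to U$ over a dense open subset $U$ of $B\times\AAA^1$, with a birational
morphism $\CC_U\to\YY$ over $B$. By (3.2.1), the topological class of $\xi$ has zero
image in $H^0(U_\C,R^2g_*\Q\otimes V)$. So it defines
$$
\xi_1\in H^1(U_\C,R^1g_*\Q\otimes V).
$$
Suppose $\xi_1=0$, and restrict to the affine curve $U_b$ over a general point
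$b\in B(\C)$. We see that the class in (4.1.1), with coefficients in $V_b$, vanishes
on a dense open subset of $Y_b$. It is then a combination of divisor classes with
coefficients in $V_b$. So the surjection $H^2(Y_b,\Q(2))\to V_b$ factors through a
sum of copies of $\Q(1)$. This is impossible, since $V_b$ has a component of type
$(-2,0)$. Thus $\xi_1\ne0$.

A general hyperplane section $B'$ of the quasi-projective surface $U$ dominates $B$,
and $\pi_1(B'_\C)\to\pi_1(U_\C)$ is surjective ([8], Part II, 1.2). We can take $B'$
defined over $\ov E$. The restriction of $\xi_1$ to $B'$ is nonzero. Replacing $B$ by
an affine open subset of $B'$, we get a family of curves $\CC\to B$ with a
$B$-morphism $\CC\to\YY$, such that $\xi|_\CC$ has nonzero topological class. By
(3.3), this persists under further finite extensions of $K$. So we may assume that
$\CC\to B$ has a section, and that $f$ has a semistable compactification [13].
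Condition (4.3.1) is preserved by all these changes.

Now let $q:Z\to B$ be given by (3.4). Embed the function field of $Z$ into $F$ over
that of $B$. The morphism $Z\to\YY$ gives a point $P\in Y(F)$. By (4.3.1) we have
$P^*\xi=\sum a_jP_j^*\xi$ with $a_j\in\Q$. Put
$\beta=\sum a_jP_j^*\xi\in\Ext^2_B(\Q,V)$. By (4.2)(i), we have $\xi|_Z=q^*\beta$ over
a dense open subset of $B$, after a finite extension of $E$. On this subset
$$
\xi|_Z-\frac1p\,q^*q_*(\xi|_Z)=q^*\beta-q^*\beta=0.
$$
This contradicts (3.4).\qed

\num{4.4}{\it Proof of} (0.1) {\it in general.}
Choose a smooth irreducible locally closed subvariety $S_1\subset S$ of dimension
$d$. Embed the algebraic closure $F_1$ of $\ov k(S_1)$ into $\C$ over $\ov k$. The
restrictions of $f$, $H$ and $\xi$ to $S_1$ satisfy the hypotheses used in (4.3). So
for every $r$, the fiber over $F_1$ has $r$ points whose classes are linearly
independent.

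These points define a scheme point $u_1$ of the $r$-fold fiber product $\YY^r$ of
$\YY$ over $S$. It is a closed point of the fiber over the generic point of $S_1$. No
nontrivial linear combination of the classes ${\rm pr}_j^*\xi$ vanishes at $u_1$.

Lift a regular system of parameters of this fiber at $u_1$ to the local ring of
$\YY^r$. Its zero scheme is \'etale over $S$ at $u_1$. Let $u$ be the generic point of
the component through $u_1$. By (4.2)(ii), no nontrivial linear combination of the
${\rm pr}_j^*\xi$ vanishes at $u$. The residue field of $u$ is finite over
$\ov k(S)$, so it embeds into $F$ over $\ov k(S)$. We obtain $r$ points of $Y(F)$ whose
classes are linearly independent. Since $r$ is arbitrary, the assertion follows from
(4.1.2).\qed

\num{4.5}{\it Proof of} (0.2).
The variety $X$ comes from a variety $X_0$ over an algebraically closed subfield
$F_0\subset F$ of finite positive transcendence degree over $\Q$. Embed $F_0$ into
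$\C$, and apply (0.1)(b) with $k=\Q$ to the systems of realizations. It follows that
the Albanese kernel of $X_0$ has infinite rank. The map
$\CH_0(X_0)_\Q\to\CH_0(X)_\Q$ is injective and compatible with the Albanese maps,
so the same holds for $X$.\qed

\num{4.6}{\it Remarks.}
(i) The proof applies to cycles of other dimensions. Let $F$ and $\M$ satisfy (a) or
(b), let $X$ be a smooth proper $F$-variety, and let $Y$ be a smooth projective surface
over $F$. Suppose that $\Gamma\in\CH^j(Y\times X)_\Q$ acts nontrivially on
$H^{2,0}(Y_\C)$. Then the cycles in $L^2\CH^j(X_\C)_\Q$ defined over $F$ have infinite
dimensional image under $\Gr^2_Lcl$. Indeed, we can replace $i_*$ by $\Gamma_*$, and
take for $H$ the image of $H^2(Y,\Q_{\kk}(2))$ in $H^{2j-2}(X,\Q_{\kk}(j))$. This is a
direct summand, since pure objects are semisimple.

(ii) All points of a K3 surface which lie on rational curves have the same class in
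$\CH_0$, by Beauville and Voisin [1]. So (0.2) implies that a K3 surface over an
algebraically closed field $F\ne\ov\Q$ of characteristic zero has $F$-points lying on
no rational curve, even when $F$ is countable.

\sect{References}

\begin{itemize}
\item[{[1]}] Beauville, A. and Voisin, C., On the Chow ring of a K3 surface,
J. Alg. Geom. 13 (2004), 417--426.

\item[{[2]}] Beilinson, A., Height pairing between algebraic cycles, Lect. Notes
in Math., vol. 1289, Springer, Berlin, 1987, pp. 1--26.

\item[{[3]}] Berthelot, P. and Ogus, A., $F$-isocrystals and de Rham cohomology I,
Inv. Math. 72 (1983), 159--199.

\item[{[4]}] Bloch, S., Algebraic cycles and values of $L$-functions, J. Reine
Angew. Math. 350 (1984), 94--108.

\item[{[5]}] Deligne, P., Th\'eorie de Hodge II, Publ. Math. IHES 40 (1971), 5--57.

\item[{[6]}] Dwork, B., On $p$-adic differential equations II, Ann. Math. 98
(1973), 366--376.

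\item[{[7]}] Geyer, W.-D., Galois groups of intersections of local fields, Israel
J. Math. 30 (1978), 382--396.

\item[{[8]}] Goresky, M. and MacPherson, R., Stratified Morse theory, Springer,
Berlin, 1988.

\item[{[9]}] Green, M., Griffiths, P. and Paranjape, K., Cycles over fields of
transcendence degree 1, Michigan Math. J. 52 (2004), 181--187
(arXiv:math/0211270).

\item[{[10]}] Gross, B., On canonical and quasi-canonical liftings, Inv. Math. 84
(1986), 321--326.

\item[{[11]}] Kahn, B., Albanese kernels and Griffiths groups (with an appendix by
Y. Andr\'e), Tunisian J. Math. 3 (2021), 589--656.

\item[{[12]}] Kato, K., Logarithmic structures of Fontaine-Illusie, in Algebraic
analysis, geometry, and number theory, Johns Hopkins Univ. Press, Baltimore,
1989, pp. 191--224.

\item[{[13]}] Kempf, G., Knudsen, F., Mumford, D. and Saint-Donat, B., Toroidal
embeddings I, Lect. Notes in Math., vol. 339, Springer, Berlin, 1973.

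\item[{[14]}] Maulik, D. and Poonen, B., N\'eron-Severi groups under
specialization, Duke Math. J. 161 (2012), 2167--2206.

\item[{[15]}] Mumford, D., Rational equivalence of $0$-cycles on surfaces, J. Math.
Kyoto Univ. 9 (1969), 195--204.

\item[{[16]}] Murre, J., On the motive of an algebraic surface, J. Reine Angew.
Math. 409 (1990), 190--204.

\item[{[17]}] Saito, M., Arithmetic mixed sheaves, Inv. Math. 144 (2001), 533--569
(arXiv:math/9907189).

\item[{[18]}] Saito, M., Filtrations on Chow groups and transcendence degree, Publ.
RIMS, Kyoto Univ. 40 (2004), 933--948.

\item[{[19]}] Schoen, C., Zero cycles modulo rational equivalence for some varieties
over fields of transcendence degree one, Proc. Symp. Pure Math. 46 (1987),
Part 2, pp. 463--474.

\item[{[20]}] Serre, J.-P., Lectures on the Mordell-Weil theorem, Vieweg,
Braunschweig, 1989.

\item[{[21]}] Steenbrink, J., Limits of Hodge structures, Inv. Math. 31 (1976),
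229--257.

\item[{[22]}] Terasoma, T., Complete intersections with middle Picard number 1
defined over $\Q$, Math. Z. 189 (1985), 289--296.

\item[{[23]}] Voisin, C., Variations de structure de Hodge et z\'ero-cycles sur les
surfaces g\'en\'erales, Math. Ann. 299 (1994), 77--103.

\item[{[24]}] Yamashita, G., The $p$-adic Lefschetz $(1,1)$ theorem in the
semistable case, and the Picard number jumping locus, Math. Res. Lett. 18 (2011),
109--126.
\end{itemize}

\bigskip\noindent

\end{document}
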